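# Monotone Bounded-Depth Complexity of Subgraph Detection: From Polynomials to Boolean Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhargav, Chen, Curticapean and Dwivedi showed that the monotone complexity of the colorful subgraph polynomial of a fixed graph $H$, at product-depth $\Delta$, has exponent $w=\mathrm{ptw}_\Delta(H)+1$. Here $\mathrm{ptw}_\Delta$ is a bounded-depth variant of treewidth. Their lower bound relies on the circuit producing exactly the right monomials.

We prove that the same exponent governs monotone *Boolean* circuits, which only have to decide whether a colorful copy of $H$ exists. A circuit of AND-depth $\Delta$ and AND-fan-in $m$ needs $\Omega((n/\log m)^w)$ AND gates. Constant $m$ recovers the algebraic lower bound without loss, and the dependence on $m$ is optimal for paths. The proof also determines the exact exponents for monotone Boolean circuits of arbitrary depth, acyclic branching programs and formulas. They are treewidth plus one, pathwidth plus one, and treedepth.

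## 1 Introduction

Finding a small pattern in a large graph is a basic algorithmic task. Dynamic programming over a decomposition of the pattern solves it, and it is natural to ask in which models this is optimal.

**Detecting small patterns.** Fix a graph $H$ with vertex set $V$, and let $k=|V|$. The input is a graph on $V\times[n]$, described by variables $x^{(uv)}_{i,j}$ for $uv\in E(H)$ and $i,j\in[n]$. The colorful subgraph polynomial and its Boolean counterpart are

$$\mathsf{ColSub}_{H,n}=\sum_{f:V\to[n]}\ \prod_{uv\in E(H)}x^{(uv)}_{f(u),f(v)},\qquad \mathsf{Sub}_{H,n}=\bigvee_{f:V\to[n]}\ \bigwedge_{uv\in E(H)}x^{(uv)}_{f(u),f(v)}.$$

We write $G_f$ for the input consisting of the single copy of $H$ selected by $f$. Throughout, $H$ has no isolated vertices and is not a matching. Isolated vertices do not affect $\mathsf{Sub}_{H,n}$, and matchings are detected by one AND of ORs.

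**Monotone algebraic circuits.** Komarath, Pandey and Rahul [KPR23] characterized the monotone circuit, branching program and formula complexity of $\mathsf{ColSub}_{H,n}$ by treewidth, pathwidth and treedepth. Bhargav, Chen, Curticapean and Dwivedi [BCCD25] introduced the pruned $\Delta$-treewidth $\mathrm{ptw}_\Delta(H)$. Their main theorem gives the lower bound $\Omega(n^{\mathrm{ptw}_\Delta(H)+1})$ at product-depth $\Delta$, together with a matching construction. Komarath and Narayanan [KN26] found the corresponding exponent $\lambda_\Delta(H)$ for bounded-depth formulas. A related parameter governs bounded-depth symmetric algebraic circuits [DDPS26].

The monotone lower bounds above splice two parse trees to obtain a monomial that does not belong to the polynomial. A Boolean circuit may produce any number of such monomials, provided that each contains a correct one. These proofs therefore say nothing about the decision problem.

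**Monotone Boolean circuits.** For cliques of constant size $k$, Razborov's approximation method [Raz85], as refined by Alon and Boppana [AB87], gives the bound $\Omega((n/\log n)^k)$.

For general patterns, the method of Li, Razborov and Rossman [LRR17] gives $n^{\kappa(H)-o(1)}$, where $\kappa(H)=\Omega(\mathrm{tw}(H)/\log\mathrm{tw}(H))$; see [KR23] for the monotone statement. The parameter $\kappa$ can be asymptotically smaller than treewidth [Ros19]. For monotone formulas, Kush and Rossman [KR23] proved $n^{\widetilde\Omega(\mathrm{td}(H)^{1/3})}$. These two bounds also hold for constant-depth computation with negations, which we do not treat.

Lifting theorems [RM99, GGKS18, LMMPZ22, dRV25] derive monotone lower bounds from resolution width and depth. They offer a route to exponents linear in treewidth or treedepth. To our knowledge, no earlier result determines the exact Boolean exponent for every pattern, with or without a depth bound.

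**Our results: Bounded-depth Boolean circuits.** We extend the main theorem of [BCCD25] from the polynomial to the decision problem.

**Theorem 1.1.** *Fix $H$ and $\Delta\ge1$, and let $w=\mathrm{ptw}_\Delta(H)+1$. Then $\mathsf{Sub}_{H,n}$ has monotone circuits of AND-depth $\Delta$ and size $O(n^w+n^2)$, with $O(n^w)$ AND gates of bounded fan-in.*

*Conversely, let $m\ge2$, and consider a monotone circuit of AND-depth at most $\Delta$ and AND-fan-in at most $m$. Suppose it rejects every input without a colorful copy of $H$ and accepts at least $\delta n^k$ of the inputs $G_f$. Then it has*

$$\Omega\big(\delta\,(n/\log m)^{w}\big)$$

*AND gates. In particular, every monotone circuit of AND-depth $\Delta$ for $\mathsf{Sub}_{H,n}$ has size $\Omega((n/\log n)^w)$, whatever its fan-in.*

The case $m=|E(H)|$ implies the lower bound of [BCCD25]. The theorem also covers every polynomial with non-negative coefficients that has the same zeros on Boolean inputs (Corollary 6.1). A logarithmic loss is unavoidable: Boolean circuits can be asymptotically smaller than algebraic ones (Proposition 6.3).

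**Our results: Other monotone models.** The same proof gives Boolean versions of the characterizations in [KPR23, KN26].

**Theorem 1.2.** *For fixed $H$ and $\Delta$, the function $\mathsf{Sub}_{H,n}$ requires*

1. *size $\Omega((n/\log n)^{\mathrm{tw}(H)+1})$ in monotone circuits of arbitrary depth;*
2. *$\Omega((n/\log n)^{\mathrm{pw}(H)+1})$ edges in acyclic monotone branching programs;*
3. *$\Omega((n/\log m)^{\lambda_\Delta(H)})$ leaves in monotone formulas of AND-depth $\Delta$ and AND-fan-in at most $m$, if $H$ is connected and $m\ge 2$;*
4. *$n^{\mathrm{td}(H)}/2^{O(\sqrt{\log n})}$ leaves in monotone formulas of arbitrary depth.*

All four exponents are optimal. Part 4 establishes the monotone case of the conjectured $n^{\Omega(\mathrm{td}(H))}$ formula lower bound [KR23].

**Our results: Arbitrary hosts.** Suppose that only the edges of a known graph $\Gamma$ on $V\times[n]$ may appear. Let $\mathsf{Sub}_{H,\Gamma}$ be the resulting restriction of $\mathsf{Sub}_{H,n}$, and assume that it is not identically zero. Let $H^\dagger$ be $H$ with its degree-one vertices deleted.

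Define $\mathrm{cov}_\Delta(H,\Gamma)$ as the least size of a family $\mathcal B$ of partial maps from $V$ to $[n]$ with the following property. For every copy $f$ of $H$ in $\Gamma$, some tree-decomposition of $H^\dagger$ of height at most $\Delta$ has $f|_Y\in\mathcal B$ for all its bags $Y$. Counts of this kind underlie the bounds of Fan, Koutris and Zhao [FKZ24] for sum-product queries.

**Theorem 1.3.** *Fix $H$ and $\Delta$. For every $\Gamma$, the function $\mathsf{Sub}_{H,\Gamma}$ has a monotone circuit of AND-depth $\Delta$ with $O(\mathrm{cov}_\Delta(H,\Gamma))$ AND gates of bounded fan-in. Every monotone circuit for it of AND-depth $\Delta$ and AND-fan-in at most $m$, where $m\ge2$, has $\Omega(\mathrm{cov}_\Delta(H,\Gamma)/(\log m)^k)$ AND gates.*

**Proof idea.** As in [KPR23, BCCD25], we turn each parse tree into a tree-decomposition and show that a gate can serve a large bag for only few copies of $H$. The bags can no longer be read off the monomials. We define them as kernels of sunflowers among the copies that a gate accepts.

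Gluing the edges of a parse tree along these bags produces a graph of bounded treewidth, and we show that this graph contains $H$. Otherwise it has an $H$-free quotient of constant size, and the circuit accepts a random blow-up of that quotient.

Testing sunflowers against random colorings goes back to [Raz85], and similar negative inputs appear in lifting. The quotient comes from Nešetřil and Ossona de Mendez [NO06, NO08]. Our addition is to classify the copies at each gate by their homomorphisms into all small graphs, which lets these tools work along a single parse tree.

## 2 Preliminaries

Logarithms have base two. Implicit constants depend only on $H$, and on $\Delta$ when it is fixed. We identify an *assignment* $f:V\to[n]$ with the set $\{(v,f(v)):v\in V\}$.

### 2.1 Monotone Boolean computation

A *monotone circuit* consists of input gates and of AND and OR gates of unbounded fan-in. We assume that constants and parallel wires have been eliminated. The *size* is the number of gates, including input gates. The *AND-depth* is the largest number of AND gates on a path, and the *AND-fan-in* is the largest fan-in of an AND gate. In a *formula*, every gate has fan-out at most one, and the input gates are called leaves.

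Input gates and AND gates are called *atoms*, and a disjunction of atoms is a *clause*. After merging OR gates, every AND gate is a conjunction of clauses, and the output is a clause $C_{\rm out}$. Merging preserves the atoms and the AND-depth, does not increase the AND-fan-in, and takes formulas to formulas.

An *acyclic monotone branching program* is a directed acyclic graph with a source and a sink, whose edges are labeled by variables or by $1$. It accepts if all labels on some source-sink path are true.

### 2.2 Graph theory

An *$H$-colored graph* has vertices colored by $V$ such that the colors of adjacent vertices are adjacent in $H$. Inputs are $H$-colored by their first coordinate. Homomorphisms between $H$-colored graphs are required to preserve colors.

A *copy* of $H$ consists of one vertex $y_v$ of each color $v$, with $y_uy_v$ an edge for all $uv\in E(H)$. A graph without a copy is *$H$-free*. Any graph with a homomorphism to an $H$-free graph is itself $H$-free. We call a circuit *sound* if it rejects all $H$-free inputs.

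A *tree-decomposition* places bags of vertices on the nodes of a rooted tree. Each edge must lie in some bag, and the nodes containing any vertex $b$ must form a nonempty subtree. We write $\mathrm{top}(b)$ for the root of this subtree. The *width* is the largest bag size minus one, and the *height* is the largest number of nodes on a root-to-leaf path. Treewidth $\mathrm{tw}$ is the least width, and pathwidth $\mathrm{pw}$ is the least width when the tree is a path.

**Definition 2.1** ([BCCD25]). The number $\mathrm{ptw}_\Delta(H)$ is the least width of a tree-decomposition of $H^\dagger$ of height at most $\Delta$.

**Definition 2.2** ([KN26]). A *baggy elimination tree* of a connected graph $H$ is a rooted tree whose nodes carry nonempty sets partitioning $V$. The ends of each edge must lie in equal or ancestor-related nodes. Its *cost* is the largest number of vertices on a root-to-leaf path. Its *depth* is the largest number of nodes on such a path, where the last node is not counted if it carries only degree-one vertices. The least cost at depth at most $\Delta$ is $\lambda_\Delta(H)$.

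The *treedepth* $\mathrm{td}(H)$ is the least height of a rooted forest on $V$ in which adjacent vertices are ancestor-related. Replacing each set by a path shows that $\lambda_\Delta(H)\ge\mathrm{td}(H)$.

## 3 Kernels and small quotients

This section provides two combinatorial tools. Both are forms of known arguments, and we prove them in the form we need.

### 3.1 Sunflower kernels

Let $\mathcal S$ be a family of assignments and let $p\ge2$. A set $\psi\subseteq V\times[n]$ is a *$p$-kernel* of $\mathcal S$ if there are $f_1,\dots,f_p\in\mathcal S$ containing $\psi$ such that the sets $f_i\setminus\psi$ are pairwise disjoint. We allow repetitions, so every member of $\mathcal S$ is a $p$-kernel. The following is the argument of Erdős and Rado [ER60].

**Lemma 3.1.** *There are sets $Z(\psi)\subseteq V\times[n]$ of size at most $kp$, one for each $\psi$, with the following property. Every $f\in\mathcal S$ contains a $p$-kernel $\{z_1,\dots,z_r\}$, where $0\le r\le k$ and $z_i\in Z(\{z_1,\dots,z_{i-1}\})$ for all $i$.*

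*Proof.* If $\psi$ is a $p$-kernel, put $Z(\psi)=\emptyset$. Otherwise, take a maximal collection of members of $\mathcal S$ that contain $\psi$ and are pairwise disjoint outside $\psi$. It has fewer than $p$ members. Let $Z(\psi)$ be their union minus $\psi$.

In the second case, every $f\in\mathcal S$ containing $\psi$ differs from $\psi$, and hence meets $Z(\psi)$ by maximality. Given $f$, start with $\psi=\emptyset$ and add an element of $f\cap Z(\psi)$ as long as $\psi$ is not a $p$-kernel. This stops at $\psi=f$ at the latest. ∎

### 3.2 Quotients of graphs of bounded treewidth

The next lemma is a colored version of the restricted duality theorem of [NO06, NO08], and we follow their method.

**Lemma 3.2.** *There is a constant $q=q(H)$ with the following property. Let $W$ be an $H$-free $H$-colored graph that has a tree-decomposition with bags of size at most $k$. Then $W$ has a homomorphism to an $H$-free $H$-colored graph on $V\times[q]$.*

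*Proof.* We tag the vertices, shrink the subgraphs that use few tags, and combine the shrinking maps.

*Step 1: Tags.* Order the vertices $b$ of $W$ by increasing depth of $\mathrm{top}(b)$, breaking ties arbitrarily. Draw an arc from $b$ to each earlier vertex in the bag at $\mathrm{top}(b)$. All out-degrees are below $k$.

Let $K$ be a connected subgraph of $W$ with first vertex $a$. The nodes whose bags meet $K$ form a subtree with root $\mathrm{top}(a)$. We claim that every other vertex $b$ of $K$ has an arc to a vertex of $K$. If $\mathrm{top}(b)=\mathrm{top}(a)$, there is an arc to $a$. Otherwise, since $K$ is connected, the bag at $\mathrm{top}(b)$ shares a vertex of $K$ with its parent bag, and that vertex precedes $b$. This proves the claim. It follows that $a$ is reachable from $b$ by a directed path within $K$.

Process the vertices in order. Give each a *tag* in $[k^{k+1}]$ that differs from the tags of all other vertices reachable from it by at most $k$ arcs. Suppose $K$ uses at most $k$ tags. Then a directed path in $K$ has at most $k$ vertices, since $k+1$ consecutive vertices would have distinct tags. Hence the tag of $a$ occurs only once in $K$.

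*Step 2: Shrinking.* We show by induction on $j\le k$ that there are numbers $M(j,\ell)$ with the following property. Let $K$ be an induced subgraph of $W$ that uses at most $j$ tags and whose vertices carry marks from a set of size $\ell$. Then $K$ has a mark-preserving graph homomorphism to an induced subgraph of itself with at most $M(j,\ell)$ vertices.

For $j=0$, the graph is empty. Let $j\ge1$, and first suppose that $K$ is connected. Delete a vertex $a$ with a unique tag, and append to each remaining mark a bit recording adjacency to $a$. Apply induction and extend the resulting map by $a\mapsto a$. The target has at most $M(j-1,2\ell)+1$ vertices.

For general $K$, do this in each component. Then send all targets that are isomorphic as marked graphs to one representative. The number of representatives is bounded in terms of $j$ and $\ell$, which completes the induction.

For a set $S$ of at most $k$ tags, let $W_S$ be induced by the vertices with tags in $S$. Using the colors as marks, we get a homomorphism $\rho_S$ from $W_S$ to a subgraph of $W$ with at most $M(k,k)$ vertices. Number the vertices of this subgraph by elements of $[M(k,k)]$.

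*Step 3: The quotient.* Label each vertex $b$ by its color, its tag, and the number of $\rho_S(b)$ for every such $S$ containing its tag. The number of possible labels is a constant $q$. Let $U$ have the occurring labels as vertices and the images of the edges of $W$ as edges. Labeling is then a homomorphism $W\to U$.

Suppose labels $(\ell_v)_{v\in V}$ form a copy of $H$ in $U$, and let $S$ be the set of their tags. Let $y_v$ be the vertex of $W$ recorded in the $S$-entry of $\ell_v$. It has color $v$. For $uv\in E(H)$, the edge $\ell_u\ell_v$ is the image of an edge $bb'$ of $W_S$. Thus $y_uy_v=\rho_S(b)\rho_S(b')$ is an edge of $W$. This gives a copy of $H$ in $W$, a contradiction.

So $U$ is $H$-free. Adding isolated vertices gives it the vertex set $V\times[q]$. ∎

## 4 Upper bounds in Theorems 1.1–1.3

The upper bounds use the usual dynamic program, as in [BCCD25]. Take a tree-decomposition $(T,(Y_t))$ of $H^\dagger$ of height at most $\Delta$ and a family $\mathcal B$ of partial assignments.

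Assign each edge of $H^\dagger$ to a node whose bag contains it. Assign each edge with exactly one endpoint $u$ in $H^\dagger$ to a node containing $u$. Assign the isolated edges of $H$ to the root.

For each node $t$ and each $\varphi\in\mathcal B$ with domain $Y_t$, create an AND gate $g_{t,\varphi}$ with the following inputs:

- for each edge $e$ assigned to $t$, the OR of the variables $x^{(e)}_{i,j}$ consistent with $\varphi$;
- for each child $t'$, the OR of the gates $g_{t',\varphi'}$ such that $\varphi'$ agrees with $\varphi$ on $Y_t\cap Y_{t'}$.

The output is the OR of the gates at the root. It accepts exactly when the input has a copy $f$ with $f|_{Y_t}\in\mathcal B$ for all $t$. The AND-depth is at most $\Delta$.

We may assume that $T$ has at most $k+1$ nodes. To arrange this, contract each node whose bag is contained in its parent's bag into that parent. Every remaining non-root node is then $\mathrm{top}(v)$ for some $v$. The circuit therefore has bounded AND-fan-in and $O(|\mathcal B|)$ non-input gates.

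For Theorem 1.1, take an optimal decomposition and let $\mathcal B$ contain all partial assignments of size at most $w$. For Theorem 1.3, take an optimal $\mathcal B$, set the variables outside $\Gamma$ to zero, and form the OR over the boundedly many decompositions of height at most $\Delta$ with at most $k+1$ nodes.

The exponents in Theorem 1.2 are attained by the monotone constructions of [KPR23, KN26], with sums read as ORs and products as ANDs.

## 5 Lower bounds in Theorems 1.1–1.3

Fix a sound circuit with $s$ AND gates, AND-depth at most $D$, and AND-fan-in at most $m$, where $m\ge2$. Let $q$ be as in Lemma 3.2. Choose an integer $p\ge2$ with

$$\exp(p/q^k)>q^{2k}\,m\,N,\qquad\text{where } N=\min\{(mp)^D,\ s\,n^k\}.\tag{5.1}$$

Taking logarithms shows that two choices are available:

- **(A)** $p=O(\log m)$, when $D=\Delta$ is fixed;
- **(B)** $p=O(\log(smn))$, with a constant independent of $D$.

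### 5.1 Bags for Boolean gates

An atom or clause *accepts* $f$ if it is true on $G_f$. For each clause $C$ and each $f$ that it accepts, fix an atom $a(C,f)$ of $C$ that accepts $f$.

If an atom $a$ accepts $f$, the *parse tree* $T(a,f)$ has root $a$. When $a$ is an AND gate, the root has one subtree $T(a(C,f),f)$ for each clause $C$ of $a$. The leaves are exactly the occurrences of input gates. When the circuit accepts $f$, we put $T_f=T(a(C_{\rm out},f),f)$.

For each atom $a$ and each $f$ accepted by $a$, we will define

- a set $B(a,f)\subseteq f$, whose set of colors is denoted by $X(a,f)$;
- an $H$-colored graph $W(a,f)$ with one distinguished *terminal* of each color in $X(a,f)$.

These objects determine the *type* of $(a,f)$, which is the pair $(X(a,f),R(a,f))$ defined as follows. Consider pairs $(U,\eta)$, where $U$ is an $H$-colored graph on $V\times[q]$ and $\eta:X(a,f)\to[q]$. The set $R(a,f)$ contains $(U,\eta)$ if some homomorphism $W(a,f)\to U$ sends the terminal of each color $v$ to $(v,\eta(v))$. The number of possible types depends only on $H$.

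The definition proceeds through the atoms in topological order.

1. For an input gate $a=x^{(uv)}_{i,j}$, put $B(a,f)=\{(u,i),(v,j)\}$. The graph $W(a,f)$ is a single edge between terminals of colors $u$ and $v$.

2. For an AND gate $g$, the *profile* of $(g,f)$ is the set of types of the pairs $(a(C,f),f)$, where $C$ ranges over the clauses of $g$. Let $\mathcal S(g,\tau)$ be the family of assignments accepted by $g$ with profile $\tau$. Apply Lemma 3.1 to each of these families, and let $B(g,f)$ be the $p$-kernel it provides for $f$.

3. To form $W(g,f)$, take a new terminal of each color in $X(g,f)$ and disjoint copies of the graphs $W(a(C,f),f)$. For each $C$ and each $v\in X(g,f)\cap X(a(C,f),f)$, identify the old terminal of color $v$ with the new one. Merge parallel edges. Only the new terminals remain distinguished.

Profiles are sets of types, so their number also depends only on $H$, however large the fan-in is.

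**Claim 5.1.** *Let $(U,\eta)\in R(g,f)$, and let $(X',R')$ belong to the profile of $(g,f)$. Then there is $\eta'$ with $(U,\eta')\in R'$ that agrees with $\eta$ on $X(g,f)\cap X'$.*

*Proof.* Some clause $C$ gives a pair $(a(C,f),f)$ of type $(X',R')$. Restrict the homomorphism $W(g,f)\to U$ to the corresponding copy of $W(a(C,f),f)$. ∎

By construction, the terminals introduced at the nodes of $T(a,f)$ are the bags of a tree-decomposition of $W(a,f)$. These bags have size at most $k$, and every edge of $W(a,f)$ is the bag of a leaf.

### 5.2 Tree decompositions from Boolean parse trees

The following lemma replaces the splicing argument of the algebraic proofs.

**Lemma 5.2.** *Suppose the circuit accepts $f_0$, and let $a_0=a(C_{\rm out},f_0)$. Then $W(a_0,f_0)$ contains a copy of $H$.*

*Proof.* Suppose not. By Lemma 3.2, there is a pair $(U,\eta_0)\in R(a_0,f_0)$ with $U$ being $H$-free.

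Choose $\sigma:V\times[n]\to[q]$ uniformly at random. Let $G_\sigma$ be the input in which $(u,i)$ and $(v,j)$ are adjacent exactly when $(u,\sigma(u,i))$ and $(v,\sigma(v,j))$ are adjacent in $U$. This input maps to $U$, so it is $H$-free. We will find a $\sigma$ for which the circuit accepts it.

Call a pair $(a,f)$ *matched* if $(U,\eta)\in R(a,f)$ for the map $\eta(v)=\sigma(v,f(v))$ on $X(a,f)$. The pair $(a_0,f_0)$ is matched with probability at least $q^{-k}$.

*The relevant pairs.* Let $g$ be an AND gate accepting $f$ with profile $\tau$. Fix $f_1,\dots,f_p\in\mathcal S(g,\tau)$ witnessing that $B(g,f)$ is a $p$-kernel. The *successors* of $(g,f)$ are the pairs $(a(C,f_i),f_i)$, for $i\in[p]$ and clauses $C$ of $g$.

Let $\mathcal P$ consist of all pairs reachable from $(a_0,f_0)$ by taking successors zero or more times. Each pair has at most $mp$ successors, and an AND gate can only be reached in fewer than $D$ steps. So at most $(mp)^D$ pairs in $\mathcal P$ involve an AND gate. There are also at most $sn^k$ such pairs in total. Their number is therefore at most $N$.

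*The bad events.* Fix such a pair $(g,f)\in\mathcal P$, a clause $C$ of $g$, and a map $\eta$ with $(U,\eta)\in R(g,f)$. Write $X=X(g,f)$, and let $(X_i,R_i)$ be the type of $(a(C,f_i),f_i)$.

Since $f_i$ and $f$ have the same profile at $g$, this type belongs to the profile of $(g,f)$. Claim 5.1 gives $\eta_i$ with $(U,\eta_i)\in R_i$ that agrees with $\eta$ on $X\cap X_i$. Fix these maps independently of $\sigma$. The *bad event* for $(g,f,C,\eta)$ is that no $i\in[p]$ satisfies

$$\sigma(v,f_i(v))=\eta_i(v)\quad\text{for all }v\in X_i\setminus X.\tag{5.2}$$

Condition (5.2) concerns only the values of $\sigma$ on $f_i\setminus B(g,f)$, and these sets are pairwise disjoint. The $p$ conditions are thus independent, and each holds with probability at least $q^{-k}$. Hence the bad event has probability at most $\exp(-p/q^k)$.

There are at most $Nmq^k$ bad events. By (5.1), their union has probability less than $q^{-k}$. We can therefore fix $\sigma$ so that $(a_0,f_0)$ is matched and no bad event occurs.

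*Matched atoms are true.* We show by induction in topological order that $a$ is true on $G_\sigma$ whenever $(a,f)\in\mathcal P$ is matched. For an input gate, this is the definition of $G_\sigma$.

Let $(g,f)$ be matched through $\eta$, and let $C$ be a clause of $g$. Some $i$ satisfies (5.2). For $v\in X\cap X_i$ we have $f_i(v)=f(v)$, so

$$\sigma(v,f_i(v))=\eta(v)=\eta_i(v).$$

Together with (5.2), this shows that the successor $(a(C,f_i),f_i)$ is matched. By induction its atom is true, so $C$ is true. This holds for every clause of $g$, so $g$ is true.

In particular, $a_0$ is true on $G_\sigma$. The circuit thus accepts an $H$-free input, contradicting soundness. ∎

We write $a_t$ for the atom at a node $t$ of a parse tree.

**Lemma 5.3.** *Suppose the circuit accepts $f$.*

1. *The graph $H$ has a tree-decomposition $(T_f,(Y_t))$ with $Y_t\subseteq X(a_t,f)$ for all $t$, in which every edge of $H$ is the bag of a leaf.*
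2. *Deleting the leaves of $T_f$ and the degree-one vertices of $H$ gives a tree-decomposition of $H^\dagger$ of height at most $D$. All its nodes are AND gates.*

*Proof.* For part 1, restrict the decomposition of $W(a(C_{\rm out},f),f)$ by terminals to the copy of $H$ from Lemma 5.2, and name the vertices by their colors.

For part 2, a leaf bag has at most two vertices, so distinct edges of $H$ belong to distinct leaves. A vertex of degree at least two therefore occurs in at least two leaves. It must then also occur in the parent of every leaf containing it. So all vertices and edges of $H^\dagger$ remain covered after the deletion. Deleting leaves preserves the subtree condition, and the remaining nodes are the AND gates of $T_f$. ∎

It remains to bound how often large bags occur.

**Lemma 5.4.** *Let $A$ be a set of $d$ atoms and let $r\le k$. At most $O((dp)^r n^{k-r})$ assignments $f$ satisfy*

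$$\Big|\bigcup_{a\in A,\ a\text{ accepts }f}X(a,f)\Big|\ge r.$$

*Moreover, for a fixed AND gate $g$, the set $B(g,f)$ takes $O(p^k)$ values.*

*Proof.* For $|\psi|\le k$, let $Z^*(\psi)$ contain the endpoints of all input gates in $A$. Also include the sets $Z(\psi')$ of Lemma 3.1, for all $\psi'\subseteq\psi$ and all families $\mathcal S(g,\tau)$ with $g\in A$. Then $|Z^*(\psi)|=O(dp)$.

Let $f$ be as in the statement, and let $\psi\subseteq f$ have fewer than $r$ elements. Some $B(a,f)$ with $a\in A$ is not contained in $\psi$. If $a$ is an input gate, one of its endpoints lies in $Z^*(\psi)\setminus\psi$. Otherwise, list $B(a,f)$ as $z_1,z_2,\dots$ as in Lemma 3.1. The first $z_i$ outside $\psi$ lies in $Z(\{z_1,\dots,z_{i-1}\})\subseteq Z^*(\psi)$.

Starting from $\psi=\emptyset$, we can thus reveal $r$ distinct elements of $f$, with $O(dp)$ options at each step. These elements leave at most $n^{k-r}$ possibilities for $f$.

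For the last assertion, Lemma 3.1 selects at most $\sum_{i\le k}(kp)^i$ kernels for each of the boundedly many profiles. ∎

### 5.3 Lower bounds for circuits and branching programs

*Proof of the lower bound in Theorem 1.1.* Use choice (A). By Lemma 5.3(2) and the definition of $w$, every accepted $f$ has an AND gate $g$ with $|X(g,f)|\ge w$. Lemma 5.4 with $A=\{g\}$ gives

$$\delta n^k\le s\cdot O(p^wn^{k-w}).$$

Hence $s=\Omega(\delta(n/\log m)^w)$. For the final assertion, a circuit of size above $n^k$ already meets the bound. Any smaller circuit has $\log m=O(\log n)$. ∎

*Proof of the lower bound in Theorem 1.3.* Regard the circuit as having all the variables of $\mathsf{Sub}_{H,n}$ available. It is sound, and it accepts every copy $f$ in $\Gamma$. Use choice (A), and let $\mathcal B$ consist of all subsets of the sets $B(g,f)$ for AND gates $g$.

By Lemma 5.3(2), this family is admissible in the definition of $\mathrm{cov}_\Delta(H,\Gamma)$. By Lemma 5.4, it has $O(sp^k)$ members. ∎

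*Proof of Theorem 1.2(1).* If $\mathrm{tw}(H)=1$, the bound holds because the function depends on at least $n^2$ variables. Otherwise, assume that the size is at most $n^k$, so that choice (B) gives $p=O(\log n)$.

For every $f$, the decomposition in Lemma 5.3(1) has a bag of size at least $\mathrm{tw}(H)+1\ge3$. This bag is not at a leaf, so it belongs to an AND gate. Apply Lemma 5.4 as above. ∎

*Proof of Theorem 1.2(2).* Assume that the program has at most $n^k$ edges, all reachable from the source. Call a possibly empty path *free* if all its labels are $1$.

For each edge $e$ labeled by a variable $x_e$, create an AND gate $g_e$. Its first clause is $x_e$. Its second clause is the OR of all $g_{e'}$ for which a free path leads from the head of $e'$ to the tail of $e$. Omit the second clause if a free path leads from the source to the tail of $e$. The output is the OR of those $g_e$ for which a free path leads from the head of $e$ to the sink. This circuit computes the same function, and choice (B) gives $p=O(\log n)$.

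In every parse tree, the AND nodes form a path and each has one leaf child. All assignments accepted by $g_e$ contain both endpoints of $x_e$. Since $p\ge2$, so does the kernel $B(g_e,f)$.

Merging each leaf bag of Lemma 5.3(1) into its parent therefore gives a path-decomposition of $H$ whose bags lie in the sets $X(g_e,f)$. One of these sets has size at least $\mathrm{pw}(H)+1$. Lemma 5.4 gives the bound. ∎

### 5.4 Lower bounds for formulas

**Lemma 5.5.** *Let $H$ be connected. If the circuit is a formula computing $\mathsf{Sub}_{H,n}$, then it has $\Omega((n/(Dp))^{\lambda_D(H)})$ leaves, with a constant depending only on $H$.*

*Proof.* Given $f$, take the decomposition of Lemma 5.3(1) and place each $v\in V$ at $\mathrm{top}(v)$. Adjacent vertices share a bag, so they are placed at equal or ancestor-related nodes. A vertex placed at a leaf has degree one, as in the proof of Lemma 5.3(2).

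Discard the nodes that receive nothing, retaining the ancestor order. Since $H$ is connected, a single tree remains. It is a baggy elimination tree of depth at most $D$.

Consequently, $T_f$ has a leaf $\ell$ such that the sets $X(a_t,f)$ on the path from $\ell$ to the root contain at least $\lambda_D(H)$ vertices together. In a formula, $\ell$ determines the at most $D+1$ atoms on this path. By Lemma 5.4, each leaf accounts for an $O((Dp/n)^{\lambda_D(H)})$ fraction of the assignments. ∎

Lemma 5.5 with choice (A) proves Theorem 1.2(3). For arbitrary depth, we first apply a simple size-depth tradeoff in the style of [BB94, BCE95].

**Lemma 5.6.** *Let $b\ge2$ and $r\ge0$ be integers. A monotone formula of fan-in two with $L\le b^r$ leaves has an equivalent monotone formula of fan-in two with at most $2^rL$ leaves and depth at most $3br$.*

*Proof.* We use induction on $r$. The case $r=0$ is trivial. Put $\theta=b^{r-1}$, and define the *level* of a gate with $L'$ leaves below it as $\lceil L'/\theta\rceil\le b$. Transform the formula from the root downward.

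At a gate of level one, apply induction. At a gate $g$ of higher level, descend through children of the same level until reaching a gate $h$ whose children both have lower level. Write $g=P(h)$. The formula $P(y)$ has fewer than $\theta$ leaves other than $y$, and monotonicity gives

$$P(y)=P(0)\vee(y\wedge P(1)).$$

Eliminate constants from $P(0)$ and $P(1)$ and apply induction to them. Keep the gate $h$ and continue at its children.

Each original leaf occurs in at most two formulas passed to the induction. Each level contributes at most three gates to a path before the path enters such a formula. Both bounds follow. ∎

*Proof of Theorem 1.2(4).* Choose a component of $H$ of maximum treedepth that is not a single edge, and set the variables of the other components to $1$. We may thus assume that $H$ is connected.

Take a formula with $L\le n^k$ leaves and convert it to fan-in two. Apply Lemma 5.6 with $r=\lceil\sqrt{k\log n}\rceil$ and $b=2^r$. The new formula has at most $2^rL$ leaves and depth $D=2^{O(\sqrt{\log n})}$. Choice (B) gives $p=O(\log n)$. Since $\lambda_D(H)\ge\mathrm{td}(H)$, Lemma 5.5 yields $L\ge n^{\mathrm{td}(H)}/2^{O(\sqrt{\log n})}$. ∎

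## 6 Consequences and optimality

We first return to monotone algebraic circuits, that is, circuits with sums, products and non-negative constants.

**Corollary 6.1.** *Let $P$ have non-negative coefficients and degree at most $d$, where $d\ge2$. Suppose that on Boolean inputs, $P$ is positive exactly when $\mathsf{Sub}_{H,n}=1$. Then every monotone algebraic circuit of product-depth $\Delta$ for $P$ has $\Omega((n/\log d)^{\mathrm{ptw}_\Delta(H)+1})$ product gates.*

*Proof.* Remove the gates computing zero, and then those that do not feed the output. Nothing cancels, so every remaining gate has degree at most $d$. Each product thus has at most $d$ nonconstant factors.

Replace sums by ORs, products by ANDs, and positive constants by $1$. After constants are eliminated, this is a circuit for $\mathsf{Sub}_{H,n}$ of AND-fan-in at most $d$. Apply Theorem 1.1. ∎

The corollary applies to all powers of $\mathsf{ColSub}_{H,n}$, and to $(1+Q)\,\mathsf{ColSub}_{H,n}$ for any $Q$ with non-negative coefficients. For $P=\mathsf{ColSub}_{H,n}$, it is the lower bound of [BCCD25].

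Their bound for the homomorphism polynomial follows as well, by the reduction of [KPR23]. Restrict the host to $H$-colored graphs on $V\times[n]$. The monomials that use each edge of $H$ exactly once then sum to $|\mathrm{Aut}(H)|\cdot\mathsf{ColSub}_{H,n}$. To extract them, split each gate into one part for each subset of $E(H)$. Products have at most $|E(H)|$ nonconstant factors, so this preserves product-depth and multiplies the number of products by a constant.

For *deciding* whether a homomorphism exists, the relevant graph is the *core* $H^\circ$, a smallest subgraph of $H$ to which $H$ maps. Homomorphisms in the next statement are uncolored.

**Corollary 6.2.** *Let $H$ be non-bipartite and let $w=\mathrm{ptw}_\Delta(H^\circ)+1$. At AND-depth $\Delta$, the monotone circuit size of deciding whether $H$ maps to a given $n$-vertex graph is $O(n^w)$ and $\Omega((n/\log n)^w)$.*

*Proof.* A graph receives a homomorphism from $H$ exactly when it receives one from $H^\circ$. Since $H^\circ$ contains a cycle, $w\ge3$. For the upper bound, substitute the adjacency matrix for each block of variables in the circuit for $\mathsf{Sub}_{H^\circ,n}$.

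For the lower bound, restrict to $H^\circ$-colored inputs with $\lfloor n/k\rfloor$ vertices per color. Composing a homomorphism from $H^\circ$ with the coloring gives an endomorphism of the core, and this is an automorphism. So a homomorphism exists exactly when a colorful copy does. Apply Theorem 1.1. ∎

Finally, we show that the logarithm in Theorem 1.1 is needed.

**Proposition 6.3.** *Let $H$ be the path on $w+2$ vertices, where $w\ge1$, so that $\mathrm{ptw}_1(H)+1=w$. For $2^w\le m\le2^n$, the function $\mathsf{Sub}_{H,n}$ has a monotone circuit of AND-depth one and AND-fan-in at most $m$ with $O((n/\log m)^w)$ AND gates. For $w=3$, it has a monotone circuit of AND-depth one and total size $O(n^3/\log^2n)$.*

*Proof.* Name the colors $0,\dots,w+1$ along the path. Partition $[n]$ into $O(n/b)$ blocks of size at most $b=\lfloor(\log m)/w\rfloor$. Fix blocks $I_1,\dots,I_w$, and put $I_{w+1}=S_0=[n]$ and $S_{w+1}=\emptyset$.

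For each choice of subsets $S_j\subseteq I_j$, $1\le j\le w$, form the clause

$$\bigvee_{j=0}^{w}\ \bigvee_{i\in S_j}\ \bigvee_{i'\in I_{j+1}\setminus S_{j+1}}x^{(j,j+1)}_{i,i'}.$$

A colorful path through the blocks starts in $S_0$ and ends outside $S_{w+1}$, so it satisfies all these clauses. If there is no such path, let $S_j$ be the set of vertices in $I_j$ reachable from color $0$ through $I_1,\dots,I_{j-1}$. The corresponding clause is false.

One AND gate of fan-in at most $2^{bw}\le m$ therefore detects paths through the given blocks. Taking the OR over all tuples of blocks proves the first assertion.

For $w=3$, take $b=\lfloor(\log n)/2\rfloor$. Fix the middle vertex and one block on each side of it. By the same construction, the existence of each half of the path is a conjunction of at most $2^b$ clauses, and one AND gate checks both halves.

Each clause depends only on the side, the middle vertex, one block and one subset of it. So there are $O(n^22^b)=O(n^{5/2})$ distinct clauses, and there are $O(n^3/b^2)$ AND gates. ∎

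Thus the bound on AND gates in Theorem 1.1 is tight up to a constant factor for paths at $\Delta=1$. The five-vertex path also shows that the algebraic size bound $\Omega(n^w)$ is false for Boolean circuits. We do not determine the best power of the logarithm for every pattern. Our constants grow rapidly with $H$, so we make no claim about the growing patterns used in the depth hierarchy theorem of [BCCD25].
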